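\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{cla}[teo]{Claim}
\newtheorem*{subclaim*}{Subclaim}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\rest}{\!\upharpoonright\!}
\newcommand{\BA}{{\rm BA}}
\newcommand{\MA}{{\rm MA}}

\begin{document}

\title[Side conditions and $\aleph_2$-dense sets of reals]{Side conditions, $\aleph_2$-dense sets of reals and the size of the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop an iteration with countable side conditions which preserves $\omega_2$. Starting from a supercompact cardinal, we use it to obtain a model of $\MA_{\aleph_2}$ in which all $\aleph_2$-dense sets of reals are isomorphic and the continuum is as large as we wish.
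\end{abstract}

\maketitle

\section*{Introduction}

Neeman \cite{Neeman} showed that proper forcing can be iterated with models as side conditions, and Veli\v{c}kovi\'c \cite{Vel} extended this to semiproper forcing. Both methods give new proofs of theorems about $\omega_1$, but both were designed with higher cardinals in mind. The classical test for such a method comes from a theorem of Baumgartner. A set of reals is \emph{$\lambda$-dense} if it has exactly $\lambda$ points in every nonempty open interval, and $\BA_\lambda$ says that any two $\lambda$-dense sets are order isomorphic. Baumgartner \cite{Bau1} proved the consistency of $\BA_{\aleph_1}$ and asked about $\BA_{\aleph_2}$, see also \cite{Bau2}. Abraham, Rubin and Shelah \cite{ARS} later showed that $\BA_{\aleph_1}$ is compatible with $2^{\aleph_0}>\aleph_2$.

Moore and Todor\v{c}evi\'c \cite{MT} isolated a combinatorial property $(**)$ of $\omega_2$. They proved that if $(**)$ holds, $2^{\aleph_0}\leq\aleph_2$ and $2^{\aleph_2}=\aleph_3$, then some ccc extension satisfies $\BA_{\aleph_2}$ and $2^{\aleph_0}=\aleph_3$. Neeman announced a consistency proof of $\BA_{\aleph_2}$ from large cardinals, see \cite[\S 3.4]{Larson}, which has not appeared. Recently Krueger \cite{Krueger} split $(**)$ into two statements, each of them consistent with CH, and left the consistency of their conjunction open.

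We show that $\BA_{\aleph_2}$ is consistent and that it puts no upper bound on the continuum. More precisely, if $\kappa$ is supercompact and $\theta$ is an infinite cardinal with $\theta^\kappa=\theta$, then there is a generic extension in which $\kappa=\omega_2$, all larger cardinals are preserved, and
\[
\BA_{\aleph_1}+\BA_{\aleph_2}+\MA_{\aleph_2}+2^{\aleph_0}=\theta
\]
holds. Along the way we get a model of CH and $(**)$. However, $(**)$ takes care of only $\aleph_2$ reals at a time. For the general result we add, at each of $\omega_3$ stages, $\theta$ functions on $\omega_2$ which are independent from each other and from everything that came before.

Our iteration has countable conditions, and the difficulty is to preserve $\omega_2$. Given a condition $q$ and a model $M$, we reflect $q$ to a condition $r\in M$. Then we have to extend $q$ so as to force that the infinitely many new values of $r$ respect the promises made by $q$. An extension which does this for one value may make it impossible for another. We get around this by treating the values in increasing order. The extension for a value $\gamma$ is chosen in a hull of $V_\gamma\cup\{q\}$ which omits $\gamma$, and a single element of $M$ controls the traces of all these hulls on $M$.

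Several ingredients come from earlier work. Iterating with countable conditions while collapsing a large cardinal to $\omega_2$ goes back to Laver and Shelah \cite{LS}. Our side conditions are a weak form of the symmetric systems of Todor\v{c}evi\'c and of Asper\'o and Mota \cite{AM}. Countable systems of uncountable models appear in \cite{Aspero}, \cite{AG} and \cite{Krueger}. The models themselves are variants of the Magidor models of \cite{MV}, and the residues we use are those of Mitchell \cite{Mitchell} and Neeman \cite{Neeman}. As in \cite{Vel}, every stage is a complete suborder of the later ones. The ccc argument at the end adapts ideas from \cite{ARS}, \cite{Tod} and \cite{MT}.

In \S 1 we describe the models and the hulls. The iteration is defined in \S 2, and in \S 3 we prove that its side conditions are generic. In \S 4 we add the isomorphisms. We should say what is not done here. We do not get $\BA_{\aleph_3}$, we get the full Martin's Axiom only when $2^{\aleph_0}=\aleph_3$, and we do not know if large cardinals are necessary. The standard facts about forcing that we use can be found in \cite{Jech}.

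\section{Full models}

Throughout the paper $\kappa$ is a \emph{subcompact} cardinal. This means that for every $B\subseteq H(\kappa^+)$ there are $\gamma<\kappa$, $\bar B\subseteq H(\gamma^+)$ and an elementary embedding of $(H(\gamma^+),\in,\bar B)$ into $(H(\kappa^+),\in,B)$ with critical point $\gamma$. Such a cardinal is inaccessible. By Magidor's characterization \cite{Magidor}, every supercompact cardinal is subcompact. We let $\theta=2^\kappa$ and fix a well ordering $\lhd$ of $H(\kappa^+)$.

\begin{defi}
An elementary submodel $K$ of $(H(\kappa^+),\in,\lhd)$ is \emph{full} if $K\cap\kappa$ is an ordinal $\gamma<\kappa$ and the transitive collapse of $K$ is $H(\gamma^+)$. We call $\gamma$ the \emph{height} of $K$ and denote it by $\kappa_K$.
\end{defi}

A full model has size less than $\kappa$, so it belongs to $H(\kappa^+)$. If $K$ and $K'$ are full and have the same height, we write $\Psi_{K,K'}$ for the unique isomorphism between $(K,\in)$ and $(K',\in)$.

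\begin{lemma}\label{full}
Let $K$ be a full model of height $\gamma$.
\begin{enumerate}
\item $\gamma$ is inaccessible and $K\cap V_\kappa=V_\gamma$. The elements of $K$ of size less than $\kappa$ are exactly the subsets of $K$ of size less than $\gamma$.
\item Every function from $V_\gamma$ to $K$ extends to a function in $K$ with domain $V_\kappa$.
\item If $K'$ is also full of height $\gamma$, then $\Psi_{K,K'}$ is the identity on $K\cap K'$, and $K\cap\eta=K'\cap\eta$ for every ordinal $\eta\in K\cap K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inverse $\pi$ of the collapsing map has critical point $\gamma$ and sends $\gamma$ to $\kappa$. This gives (1). If $f:V_\gamma\to K$, then $\pi^{-1}\circ f\in H(\gamma^+)$ and $\pi(\pi^{-1}\circ f)$ extends $f$. This gives (2). For (3), let $x\in K\cap K'$, let $T$ be the transitive closure of $\{x\}$, and let $e$ be the $\lhd$-least surjection from $\kappa$ to $T$. Then $K\cap T=e[\gamma]=K'\cap T$, so the two collapsing maps agree at $x$.
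\end{proof}

Fix a sufficiently large regular cardinal $\chi$. The next definition allows a full model to keep track of objects lying outside of it.

\begin{defi}\label{frame}
Let $M$ be full. A \emph{frame} for $M$ consists of an element $w\in M$ and an increasing sequence of models $H_\gamma\prec H(\chi)$, indexed by the inaccessible $\gamma<\kappa_M$, such that:
\begin{enumerate}
\item $H_\gamma$ is closed under $\omega$-sequences and $V_\gamma\cup\{M,\lhd\}\subseteq H_\gamma$,
\item if $K\in M$ is full and $w\in K$, then $H_{\kappa_K}\cap M\subseteq K$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{frames-exist}
If $M$ is full and $q\in H(\chi)$, then there is a frame for $M$ such that $q\in H_\gamma$ for all $\gamma$.
\end{lemma}

\begin{proof}
We use the hull operation of \cite[\S 1]{Vel}. Take $X\prec H(\chi)$ of size $2^{\aleph_0}$ which is closed under $\omega$-sequences and contains $q$, $M$ and $\lhd$. Let $(F_\nu:\nu<2^{\aleph_0})$ list the functions in $X$ with domain $V_\kappa$, and set
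\[
H_\gamma=\{F_\nu(z):\nu<2^{\aleph_0},\ z\in V_\gamma\}.
\]
The constant functions and the identity show that $X\cup V_\gamma\subseteq H_\gamma$. Given a formula and finitely many of the $F_\nu$, some function in $X$ picks a witness for each tuple of arguments for which there is one. So $H_\gamma\prec H(\chi)$. Since $X$ and $V_\gamma$ are closed under $\omega$-sequences, so is $H_\gamma$.

By Lemma \ref{full}(2) there is a function $w\in M$ such that $w(\nu,z)=F_\nu(z)$ whenever $z\in V_{\kappa_M}$ and $F_\nu(z)\in M$. If $K\in M$ is full and contains $w$, then it contains $w(\nu,z)$ for all $\nu<2^{\aleph_0}$ and $z\in V_{\kappa_K}$. This verifies (2).
\end{proof}

\section{The iteration}

Let us first say what we wish to add. An equivalence relation on $\kappa$ is \emph{thin} if its classes are countable. A \emph{source} is a pair $s=(i,x)$ with $i\subseteq\kappa$ in the ground model and $x<\kappa$. We write $x_s$ for $x$.

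\begin{defi}
Let $g$ be a function from a set of sources to $\kappa$, and let $R$ be a thin relation. A nonempty finite set $a\subseteq\dom(g)$ is an \emph{$R$-tangle} of $g$ if, for every $s\in a$, the ordinal $g(s)$ is $R$-equivalent to a member of
\[
\{x_{s'}:s'\in a\}\cup\{g(s'):s'\in a\setminus\{s\}\}.
\]
\end{defi}

We say that the ordinals $x_s$ and $g(s)$, for $s\in\dom(g)$, \emph{occur} in $g$. At each successor level we add a function defined on all sources. For every thin relation $R$ from the earlier stages and every finite set $u$, it will have only countably many $R$-tangles inside $u\times\kappa$.

We define posets $\PP_\alpha\subseteq H(\kappa^+)$ by induction on $\alpha\leq\kappa^+$. Suppose $\eta<\kappa^+$ and we have $\PP_\zeta$ for all $\zeta\leq\eta$. Let $\A_\eta$ be the expansion of $(H(\kappa^+),\in,\lhd)$ by a constant for $\eta$ and the predicate
\[
\{(\zeta,p,q):\zeta\leq\eta,\ p,q\in\PP_\zeta,\ q\leq p\}.
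\]
Let $\C_\eta$ be the set of full elementary submodels of $\A_\eta$. Since $\kappa$ is subcompact, every element of $H(\kappa^+)$ belongs to a member of $\C_\eta$. If $K\in\C_\eta$ and $\zeta\in K\cap\eta$, then $K\in\C_\zeta$.

The \emph{$\eta$-type} of $K\in\C_\eta$ is the transitive collapse of $K$ as a substructure of $\A_\eta$. Suppose $M,M^*\in\C_\eta$ have the same $\eta$-type and $K\in M\cap\C_\eta$. Then $\Psi_{M,M^*}$ preserves the whole structure, fixes the ordinals in $M\cap(\eta+1)$, and sends $K$ to its pointwise image. Therefore $\Psi_{M,M^*}(K)$ belongs to $\C_\eta$, has the same $\eta$-type as $K$, and has the same ordinals below $\eta$. We use this freely.

By a \emph{$\beta$-name} we mean a $\PP_\beta$-name for a thin relation, presented as a set $\dot R$ of at most $\kappa$ triples $(p,x,c)$. Here $p\in\PP_\beta$ forces that the countable set $c$ is the class of $x$, and for every $x<\kappa$ the conditions appearing with $x$ form a predense set. Thus $\beta$-names belong to $H(\kappa^+)$. Finally, ${\rm Col}(\omega_1,{<}\kappa)$ is the Levy collapse with countable conditions.

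\begin{defi}\label{main-def}
A condition $p\in\PP_\alpha$ consists of $c_p\in{\rm Col}(\omega_1,{<}\kappa)$ and, for each \emph{level} $\eta<\alpha$, countable sets $\M_p(\eta)$, $\ell_p(\eta)$, $u_p(\eta)$, $g_p(\eta)$ and $I_p(\eta)$. The last four are empty, except at countably many successor levels. We require the following.
\begin{enumerate}
\item $\M_p(\eta)\subseteq\C_\eta$ and $\bigcup_\eta\M_p(\eta)$ is countable. If $K\in\M_p(\eta)$ and $\zeta\in K\cap\eta$, then $K\in\M_p(\zeta)$.
\item Let $K,K'\in\M_p(\eta)$. If $\kappa_K=\kappa_{K'}$, then $K$ and $K'$ have the same $\eta$-type. If $\kappa_K<\kappa_{K'}$, then $K$ belongs to some member of $\M_p(\eta)$ of height $\kappa_{K'}$.
\end{enumerate}
If $\eta=\beta+1$, we also require:
\begin{enumerate}
\setcounter{enumi}{2}
\item $\ell_p(\eta)$ is a function whose domain consists of heights of members of $\M_p(\beta)$. Its value at $y$ is a pair $(b,x)$ such that $b\subseteq y$, $x<y$, and no $K\in\M_p(\eta)$ satisfies $x<\kappa_K\leq y$.
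\item $u_p(\eta)\subseteq\mathcal P(\kappa)$, and $g_p(\eta)$ is a partial function from $u_p(\eta)\times\kappa$ to $\dom(\ell_p(\eta))$. If it sends $(i,x)$ to $y$, then $\ell_p(\eta)(y)=(i\cap y,x)$.
\item $I_p(\eta)$ is a set of $\beta$-names.
\end{enumerate}
We let $q\leq p$ if every component of $q$ includes the corresponding component of $p$ and, whenever $\eta=\beta+1<\alpha$ and $\dot R\in I_p(\eta)$, the condition $q\rest\beta$ forces in $\PP_\beta$ that every $\dot R$-tangle of $g_q(\eta)$ which is contained in $u_p(\eta)\times\kappa$ is contained in $\dom(g_p(\eta))$.
\end{defi}

Here $q\rest\beta$ consists of $c_q$ and the levels below $\beta$. A condition has fewer than $\kappa$ nonempty levels, and we ignore the empty ones. So the $\PP_\alpha$ increase with $\alpha$, and $\PP=\PP_{\kappa^+}$ is the union of the earlier stages. An easy induction shows that the order is transitive.

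The purpose of the labels $\ell_p(\eta)$ is the following consequence of (4).
\begin{itemize}
\item[$(*)$] If $K$ is full, $i,i'\in K$, and $g_p(\eta)$ takes the same value $y\geq\kappa_K$ at $(i,x)$ and $(i',x')$, then $(i,x)=(i',x')$.
\end{itemize}
Indeed, distinct subsets of $\kappa$ which belong to $K$ differ below $\kappa_K$.

Suppose $p\in\PP_\alpha$, $\beta<\alpha$, and $t\in\PP_\beta$ extends $p\rest\beta$. Let $t\wedge p$ be obtained from $p$ by replacing $p\rest\beta$ with $t$. This is a condition below $t$ and $p$. It follows that $\PP_\beta$ is a complete suborder of $\PP_\alpha$.

\begin{lemma}\label{closed}
The componentwise union of a countable decreasing sequence in $\PP_\alpha$ is its greatest lower bound. If $\beta<\alpha$ and $G_\beta$ is generic for $\PP_\beta$, then $\PP_\alpha/G_\beta$ is $\sigma$-closed.
\end{lemma}

\begin{proof}
Requirements (1)--(5) pass to the union. Since tangles are finite, an induction on levels shows that the union is a lower bound and that every lower bound extends it. A decreasing $\omega$-sequence in $\PP_\alpha/G_\beta$ belongs to $V$, and by genericity the restriction of its union to $\beta$ is in $G_\beta$.
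\end{proof}

\begin{lemma}\label{cc}
$\PP$ has the $\kappa^+$-chain condition. If $M\in\C_\alpha$, then every antichain of $\PP_\alpha$ which is a subset of $M$ has size at most $\kappa_M$.
\end{lemma}

\begin{proof}
Suppose $c_p=c_q$. Suppose also that, at each level $\eta$ which is nonempty in both $p$ and $q$, the same $\eta$-types appear in $\M_p(\eta)$ and $\M_q(\eta)$, we have $\ell_p(\eta)=\ell_q(\eta)$, and $g_p(\eta)$ and $g_q(\eta)$ have the same restriction to $(u_p(\eta)\cap u_q(\eta))\times\kappa$. Then the componentwise union of $p$ and $q$ is a condition. It extends $p$, since its sources in $u_p(\eta)\times\kappa$ are those of $p$. Similarly, it extends $q$.

Let $\gamma=\kappa_M$ and consider $\gamma^+$ conditions in $M$. The types and the labels of such a condition, together with their levels, form a subset of $(M\cap\alpha)\times V_\gamma$ of size less than $\gamma$. Since $|M\cap\alpha|\leq\gamma$, we may assume that this set and $c_p$ do not depend on $p$. As $\gamma^{\aleph_0}=\gamma$, we may assume further that the countable sets $\{(\eta,i):i\in u_p(\eta)\}$ form a $\Delta$-system, and that the functions $g_p(\eta)(i,\cdot)$, for $(\eta,i)$ in the root, do not depend on $p$. Then any two of the conditions are compatible.

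Given $\kappa^+$ conditions in $\PP$, first arrange that their sets of nonempty levels form a $\Delta$-system. Then argue in the same way on its root, with $\kappa$ in place of $\gamma$.
\end{proof}

We say that $M\in\C_\alpha$ is \emph{active} in $p\in\PP_\alpha$ if $M\in\M_p(\eta)$ for all $\eta\in M\cap\alpha$. By (1), every member of $\M_p(\beta)$ is active in $p\rest\beta$. The following is immediate from the definitions.

\begin{lemma}\label{top}
Suppose $p\in\PP_{\alpha+1}$ and $p\in K\in\C_\alpha$. Adding $K$ to $\M_p(\eta)$, for all $\eta\in K\cap(\alpha+1)$, gives an extension of $p$. \qed
\end{lemma}

Suppose $M\in\C_\alpha$ is active in $q\in\PP_\alpha$. Let $\eta\in M\cap\alpha$ and let $K\in\M_q(\eta)$ have height less than $\kappa_M$. By (2), $K$ belongs to some $M^*\in\M_q(\eta)$ of height $\kappa_M$. Let $K^M=\Psi_{M^*,M}(K)$. By Lemma \ref{full}(3) this does not depend on $M^*$.

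\begin{defi}
We say that $q$ is \emph{$M$-closed} if $M$ is active in $q$ and $K^M\in\M_q(\eta)$ for all $\eta$ and $K$ as above. The \emph{trace} $\tr_M(q)$ consists of $c_q\cap M$ and the sets $\M_q(\eta)\cap M$, $\ell_q(\eta)\cap M$ and $g_q(\eta)\cap M$, for $\eta\in M\cap\alpha$. We write $\tr_M(q)\subseteq r$ if each of these sets is included in the corresponding component of $r$.
\end{defi}

The trace has fewer than $\kappa_M$ entries, all of them in $M$, so it belongs to $M$. By (3), if $\eta\in M\cap\alpha$ and $\ell_q(\eta)(y)=(b,x)$, then $x$ and $y$ are either both below $\kappa_M$ or both at least $\kappa_M$.

\begin{lemma}\label{closing}
If $M$ is active in $q$, then $q$ has an $M$-closed extension.
\end{lemma}

\begin{proof}
Add $K^M$ to $\M_q(\eta)$, for all $\eta$ and $K$ as above. No level gets a new type, and (1) holds since $K^M\cap\eta=K\cap\eta$. It remains to find, for each height $\gamma>\kappa_K$ at level $\eta$, a model of height $\gamma$ at that level which contains $K^M$. If $\gamma\geq\kappa_M$, take $M$ or a model containing $M$. Otherwise, pick $K_1,M^*\in\M_q(\eta)$ of heights $\gamma$ and $\kappa_M$ with $K\in K_1\in M^*$. Then $K^M\in K_1^M$.
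\end{proof}

Suppose now that $q$ is $M$-closed, $r\in\PP_\alpha\cap M$ and $\tr_M(q)\subseteq r$. Let $q\oplus r$ be the componentwise union of $q$ and $r$, to which we add at each level $\eta\in M\cap\alpha$ the models
\[
\Psi_{M,M^*}(K),\quad\mbox{for }K\in\M_r(\eta)\mbox{ and }M^*\in\M_q(\eta)\mbox{ of height }\kappa_M.
\]

\begin{lemma}\label{amalgam}
$q\oplus r$ belongs to $\PP_\alpha$.
\end{lemma}

\begin{proof}
Clearly $c_q\cup c_r$ is a function. At levels outside $M$ the condition $r$ is empty and nothing changes. Let $\eta\in M\cap\alpha$, and let $K$ and $M^*$ be as displayed. If $\zeta\in\Psi_{M,M^*}(K)\cap\eta$, then $\zeta\in K\cap M^*$, so $K\in\M_r(\zeta)$ and $M^*\in\M_q(\zeta)$. This gives (1).

Since $q$ is $M$-closed and $\tr_M(q)\subseteq r$, every model of $q\oplus r$ at level $\eta$ of height below $\kappa_M$ has the displayed form. So the types of height below $\kappa_M$ are those of $r$, and the others are those of $q$. If $K\in K_1\in\M_r(\eta)$, then $\Psi_{M,M^*}(K)\in\Psi_{M,M^*}(K_1)$. Moreover, $\Psi_{M,M^*}(K)$ belongs to $M^*$ and to every full model containing $M^*$. This gives (2).

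The labels at $y<\kappa_M$ are those of $r$. Any other label $(b,x)$ comes from $q$ and has $x\geq\kappa_M$. This gives (3). Finally, if a source in $M$ is in the domain of $g_q(\eta)$, then its value is below $\kappa_M$, so $g_r(\eta)$ gives it the same value. This gives (4), and (5) is clear.
\end{proof}

Note that we do not claim that $q\oplus r$ extends $q$. Arranging this is the subject of the next section.

\section{Generic conditions}

Fix $\alpha<\kappa^+$, a model $M\in\C_\alpha$ and a frame for $M$. Let $q\in\PP_\alpha$ be $M$-closed, and let $r\in\PP_\alpha\cap M$ satisfy $\tr_M(q)\subseteq r$. A source $s$ is \emph{new} at level $\eta$ if
\[
s\in u_q(\eta)\times\kappa\quad\mbox{and}\quad s\in\dom(g_r(\eta))\setminus\dom(g_q(\eta)).
\]
We always consider a new source together with its level, and call $g_r(\eta)(s)$ its \emph{value}.

\begin{defi}\label{good}
Let $s$ be new at level $\eta=\beta+1$, with value $y$. Let $Z$ consist of the ordinals which occur in $g_q(\eta)$ and the ordinals below $y$ which occur in $g_r(\eta)$.
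\begin{enumerate}
\item $s$ is \emph{settled} if $g_r(\eta)$ sends no other source in $u_q(\eta)\times\kappa$ to $y$ and, for all $\dot R\in I_q(\eta)$ and $z\in Z$, the condition $q\rest\beta$ forces that $y$ is not $\dot R$-equivalent to $z$.
\item $s$ is \emph{guarded} if $q\in H_y$ and some $K\in\M_r(\beta)$ of height $y$ contains $w$. We call such a $K$ a \emph{guard} of $s$.
\end{enumerate}
A pair $(q,r)$ as above is \emph{good} if every new source is settled or guarded.
\end{defi}

A \emph{residue} of $q\in\PP_\alpha$ in $M$ is a condition $e\in\PP_\alpha\cap M$ all of whose extensions in $\PP_\alpha\cap M$ are compatible with $q$. The following is our main technical result.

\begin{teo}\label{main-thm}
Suppose $\alpha<\kappa^+$ and $M\in\C_\alpha$.
\begin{itemize}
\item[(A)] If $(q,r)$ is good with respect to some frame for $M$, then $q$ and $r$ are compatible.
\item[(B)] If $M$ is active in $q\in\PP_\alpha$, then $q$ has a residue in $M$.
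\item[(C)] Suppose $M$ is active in $q\in\PP_\alpha$ and $A:\kappa\to\PP_\alpha$ belongs to $M$. If $q$ is compatible with some $A(\xi)$, then it is compatible with $A(\xi)$ for some $\xi<\kappa_M$.
\item[(D)] If $M$ is active in $q\in\PP_\alpha$ and $\dot R\in M$ is an $\alpha$-name, then $q$ forces that $\kappa_M$ is a union of $\dot R$-classes.
\end{itemize}
\end{teo}

\begin{proof}
We prove the four statements by simultaneous induction on $\alpha$. Most of the work goes into (A), for which we fix the frame.

\begin{cla}\label{end}
If $(q,r)$ is good and all new sources are settled, then $q\oplus r$ extends $q$ and $r$.
\end{cla}

\begin{proof}
Let $t=q\oplus r$. We verify the definition of the order by induction on levels. Let $\eta=\beta+1$, so that we already know $t\rest\beta\leq q\rest\beta$.

First let $\dot R\in I_q(\eta)$. Suppose $a$ is a finite subset of $\dom(g_t(\eta))\cap(u_q(\eta)\times\kappa)$ which is not contained in $\dom(g_q(\eta))$. Let $s$ be a new source in $a$ whose value $y$ is as large as possible. Since $s$ is settled, the other new sources in $a$ have smaller values. So the set $Z$ of Definition \ref{good} contains $x_{s'}$ for all $s'\in a$, and contains the value of every $s'\in a\setminus\{s\}$. Hence $q\rest\beta$ forces that $a$ is not an $\dot R$-tangle.

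Now let $\dot R\in I_r(\eta)$. Then $\eta$ and $\dot R$ belong to $M$, and $u_r(\eta)\subseteq M$. Suppose $a$ is a finite subset of $\dom(g_t(\eta))\cap(u_r(\eta)\times\kappa)$ which is not contained in $\dom(g_r(\eta))$. Since $\tr_M(q)\subseteq r$, the largest value $y$ of $g_t(\eta)$ on $a$ is above $\kappa_M$. By $(*)$ it is taken only once on $a$. Also $x_s<y$ for all $s\in a$. By (2) and (3) of Definition \ref{main-def}, some $K\in\M_q(\beta)$ of height $y$ contains $M$, and therefore $\dot R$. By (D) at $\beta$, the condition $q\rest\beta$ forces that $y$ is not $\dot R$-equivalent to any smaller ordinal. So again it forces that $a$ is not an $\dot R$-tangle.
\end{proof}

\begin{cla}\label{step}
Suppose $(q,r)$ is good and $\gamma$ is the least value of an unsettled new source. Then there is a good pair $(q',r')$, with $q'\leq q$ and $r'\leq r$, all of whose unsettled new sources have values above $\gamma$.
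\end{cla}

\begin{proof}
Among the unsettled new sources with value $\gamma$ choose one, say $s$ at level $\eta=\beta+1$. It is guarded. Let $K$ be a guard and let $H=H_\gamma$. Thus
\[
q\in H,\qquad H\cap M\subseteq K,\qquad\gamma\notin H.
\]
If $i\in u_q(\zeta)$, then $\zeta$ and $i$ belong to $H$, since there are only countably many such pairs. In particular, $\beta\in H$. If moreover $g_r(\zeta)$ is defined at some $(i,x)$, then $\zeta$ and $i$ belong to $M$, and so to $K$.

It follows from $(*)$ that $g_r(\eta)$ sends no other source in $u_q(\eta)\times\kappa$ to $\gamma$. If $\zeta<\eta$ is the level of a new source, then $K\in\M_r(\zeta)$, so by Definition \ref{main-def}(3) its value is not $\gamma$. Since this applies to any choice of $s$, we conclude that $s$ is the only unsettled new source with value $\gamma$.

Let $Z$ be the set associated with $s$ in Definition \ref{good}. It is a countable subset of $H$, so $Z\in H$. Let $D$ be the set of conditions in $\PP_\beta$ which decide the $\dot R$-class of $z$, for all $\dot R\in I_q(\eta)$ and $z\in Z$. Then $D$ is dense and open, and $D\in H$.

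\begin{subclaim*}
There are $t\in D\cap H$ and $\bar r\in\PP_\beta\cap M$ such that $t\leq q\rest\beta$, $\bar r\leq r\rest\beta$, $t$ is $M$-closed, $\tr_M(t)\subseteq\bar r$, and the following holds. If $\zeta,s'\in H$ and $g_{\bar r}(\zeta)(s')<\gamma$, then $s'\in\dom(g_t(\zeta))$.
\end{subclaim*}

\begin{proof}
We build decreasing sequences $(t_n)$ in $\PP_\beta\cap H$ and $(r_n)$ in $\PP_\beta\cap M$ such that $t_n$ and $r_n$ are compatible. Let $t_0=q\rest\beta$ and $r_0=r\rest\beta$. Since $\beta\in M$, we have $M\in\C_\beta$. Every model of the frame which contains $q$ also contains $\beta$, and hence $t_0$. Therefore $(t_0,r_0)$ is good, and by (A) at $\beta$ these conditions are compatible.

Suppose we have $t_n$ and $r_n$. Let $\sigma$ be the set of all $(\zeta,s',y)$ such that $\zeta,s'\in H$ and $g_{r_n}(\zeta)(s')=y<\gamma$. This is a countable subset of $H$, so $\sigma\in H$. Let $O$ be the set of all $e\in\PP_\beta\cap M$ for which there is an $M$-closed $t'\leq t_n$ in $D$ such that:
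\begin{itemize}
\item $g_{t'}(\zeta)(s')=y$, for all $(\zeta,s',y)\in\sigma$,
\item $e$ is a residue of $t'$ in $M$ and $\tr_M(t')\subseteq e$.
\end{itemize}
Then $O\in H$.

Let us check that $r_n$ has an extension in $O$. Take an $M$-closed $t'\in D$ below $t_n$ and $r_n$. By (B) at $\beta$ it has a residue $e_0$ in $M$. A common extension of $e_0$ and $t'$ lies below $e_0$ and $r_n$ and includes $\tr_M(t')$. By elementarity some $e\in\PP_\beta\cap M$ has these three properties, and then $e\in O$.

Take an antichain which is maximal among the antichains contained in $O$. By Lemmas \ref{cc} and \ref{full}(2), it has the form $A[\kappa_M]$ for some $A:\kappa\to\PP_\beta$ in $M$. By the elementarity of $H$ we may choose the antichain and $A$ in $H$. Then $A\in K$. Now $r_n$ is compatible with some $A(\xi)$, and $K$ is active in $r_n$. By (C) at $\beta$, applied to $K$, we can take $\xi<\gamma$. So $A(\xi)\in O\cap H$, and we can find $t_{n+1}\in H$ witnessing that $A(\xi)\in O$. Let $r_{n+1}\in M$ be a common extension of $r_n$ and $A(\xi)$ in $\PP_\beta$. Then $r_{n+1}$ is compatible with $t_{n+1}$ and includes its trace.

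Let $t$ and $\bar r$ be the unions of the two sequences. They belong to $H$ and $M$ respectively, and they are as required.
\end{proof}

Set $q'=t\wedge q$ and $r'=\bar r\wedge r$. Then $q'$ is $M$-closed, $q'\in H$, $r'\in M$ and $\tr_M(q')\subseteq r'$. Consider a source $s'$ which is new for $(q',r')$ at level $\zeta$, with value $y$. We show that either it is settled, or it is guarded and $y>\gamma$.

\medskip
\noindent{\bf Case 1.} Assume $\zeta<\beta$. Since $t\in H$, both $\zeta$ and the first coordinate of $s'$ belong to $H$. If $y<\gamma$, then $s'\in H$, and by the Subclaim $s'$ is not new. So $y\geq\gamma$. Since $\zeta\in H\cap M\subseteq K$, the model $K$ belongs to both $\M_{r'}(\zeta)$ and $\M_{r'}(\zeta-1)$. The former implies that $y\neq\gamma$. The latter then implies that some member of $\M_{r'}(\zeta-1)$ of height $y$ contains $K$, and hence $w$. As $q'\in H\subseteq H_y$, the source $s'$ is guarded.

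\medskip
\noindent{\bf Case 2.} Assume $\zeta\geq\beta$. This level has not changed in either condition. So $s'$ was new for $(q,r)$, and if it was settled it remains so. The source $s$ at level $\eta$ is now settled. Indeed, the classes of the members of $Z$ decided by $t$ are countable elements of $H$, so they are subsets of $H$ and do not contain $\gamma$. Any other source which was unsettled has value $y>\gamma$ and was guarded. It is still guarded, because $q'\in H\subseteq H_y$.
\end{proof}

\begin{cla}\label{limit}
Suppose $\delta$ is a countable limit ordinal and $(q_k,r_k)$, for $k<\delta$, are good pairs decreasing in both coordinates. Let $q_\delta$ and $r_\delta$ be the unions. Then $(q_\delta,r_\delta)$ is good. Moreover, each of its unsettled new sources is an unsettled new source of $(q_k,r_k)$ for all large enough $k<\delta$.
\end{cla}

\begin{proof}
Clearly $q_\delta$ is $M$-closed, $r_\delta\in M$ and $\tr_M(q_\delta)\subseteq r_\delta$. Let $s$ be an unsettled new source, with value $y$. It is new for $(q_k,r_k)$ for all large $k$. The fact that it is unsettled is witnessed by one other source, or by one name $\dot R$ and one ordinal $z$. These are present at all large stages, and what $q_\delta$ does not force is not forced by $q_k$ either. So $s$ is unsettled, and hence guarded, at all large stages. It follows that a tail of the $q_k$ lies in $H_y$, so $q_\delta\in H_y$. A guard from any of these stages is still present in $r_\delta$.
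\end{proof}

We can now prove (A). Starting with $(q_0,r_0)=(q,r)$, apply Claim \ref{step} at successor stages and Claim \ref{limit} at countable limit stages, for as long as there are unsettled new sources. The least values $\gamma_k$ of such sources are strictly increasing. Suppose this goes on for $\omega_1$ steps. For each limit $\delta$, the ordinal $\gamma_\delta$ is a value of some $g_{r_k}(\eta)$ with $k<\delta$. By Fodor's lemma the same $k$ works for uncountably many $\delta$. This is impossible, since $r_k$ has only countably many values. So we reach a pair to which Claim \ref{end} applies, and this gives a common extension of $q$ and $r$.

We turn to (B). Suppose $q$ has no residue. Then the conditions incompatible with $q$ are dense in $\PP_\alpha\cap M$. By Lemmas \ref{cc} and \ref{full}(2), there is $A:\kappa\to\PP_\alpha$ in $M$ such that $A[\kappa_M]$ is a maximal antichain of $\PP_\alpha\cap M$ consisting of such conditions. By elementarity the range of $A$ is predense in $\PP_\alpha$. Choose an $M$-closed $q'\leq q$ which extends some $A(\xi)$. By Lemma \ref{frames-exist}, fix a frame for $M$ all of whose models contain $q'$. Let
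\[
J=\{(\eta,i)\in M:i\in u_{q'}(\eta)\}.
\]
Consider the following properties of a condition $r\in\PP_\alpha$.
\begin{itemize}
\item[(i)] $r\leq A(\xi)$ for some $\xi$, and $\tr_M(q')\subseteq r$.
\item[(ii)] If $(\eta,i)\in J$, $g_r(\eta)(i,x)=y$, and this entry is not in $\tr_M(q')$, then some member of $\M_r(\eta-1)$ of height $y$ contains $w$.
\end{itemize}
They are expressible in $\A_\alpha$ with parameters from $M$. The condition $q'$ itself has them. Indeed, in (ii) we have $y>\kappa_M$ and $M\in\M_{q'}(\eta-1)$, so some model of height $y$ at that level contains $M$, and hence $w$. Therefore some $r\in M$ satisfies (i) and (ii), with $\xi<\kappa_M$. By (ii) every new source of $(q',r)$ is guarded. By (A), $q'$ and $r$ are compatible. This contradicts the fact that $A(\xi)$ is incompatible with $q$.

For (C), let $q'$ extend $q$ and some $A(\xi)$, and let $e$ be a residue of $q'$ in $M$. Then $e$ is compatible with $A(\xi)$. By elementarity there are $\xi'<\kappa_M$ and a common extension of $e$ and $A(\xi')$ in $M$. This extension is compatible with $q'$, so $A(\xi')$ is compatible with $q$.

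For (D), fix $x<\kappa_M$ and an enumeration in $M$, indexed by $\kappa$, of the triples $(p,x,c)\in\dot R$. By (C), every extension of $q$ is compatible with the first coordinate of such a triple in $M$. For that triple we have $c\subseteq\kappa_M$. This completes the proof of Theorem \ref{main-thm}.
\end{proof}

Let $G$ be $V$-generic for $\PP$. We write $W=V[G]$ and $W_\alpha=V[G\cap\PP_\alpha]$. For $\beta<\kappa^+$ let
\[
g_\beta=\bigcup\{g_p(\beta+1):p\in G\}.
\]
Then $g_\beta\in W_{\beta+2}$.

\begin{teo}\label{prep}
$W$ has no new $\omega$-sequences and satisfies {\rm CH}. In $W$ we have $\kappa=\omega_2$, and all larger cardinals are preserved. Moreover, the following hold for every $\beta<\kappa^+$.
\begin{enumerate}
\item $g_\beta$ is defined on all sources, and $g_\beta(i,\cdot)$ is injective for every $i$.
\item If $R\in W_\beta$ is thin and $u\subseteq\mathcal P(\kappa)^V$ is finite, then there is a countable set $D$ which includes every $R$-tangle of $g_\beta$ contained in $u\times\kappa$.
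\end{enumerate}
\end{teo}

\begin{proof}
In view of Lemmas \ref{closed} and \ref{cc} and the presence of the Levy collapse, for the first two sentences it suffices to see that $\kappa$ remains regular. Consider a condition $p$ and a name for a function from some $\mu<\kappa$ to $\kappa$. The name is given by $\mu$ antichains of size at most $\kappa$, together with the values they decide. These antichains and $p$ lie in some $\PP_\alpha$ with $\alpha<\kappa^+$. Take $M\in\C_\alpha$ containing all of this. By Lemma \ref{top}, $M$ is active in some extension of $p$. By Theorem \ref{main-thm}(C), that extension forces the function to be bounded by $\kappa_M$.

Let $\eta=\beta+1$. The injectivity in (1) follows from Definition \ref{main-def}(4). Suppose $p$ is a condition and $g_p(\eta)$ is undefined at $(i,x)$. Extending $p\rest\beta$, we may assume that it decides the $\dot R$-classes of $x$ and of all ordinals occurring in $g_p(\eta)$, for all $\dot R\in I_p(\eta)$. Let $Y$ be the union of these classes with $\dom(\ell_p(\eta))\cup\{x\}$. This set is countable. Let $\delta$ be the least height above $x$ of a member of $\M_p(\eta)$, or $\kappa$ if there is none.

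We claim that some $t\leq p\rest\eta$ in $\PP_\eta$ has a model at level $\beta$ whose height $y$ satisfies $\sup(Y\cap\delta)<y<\delta$. If $\delta=\kappa$, this follows from Lemma \ref{top}. Otherwise let $M\in\M_p(\eta)$ have height $\delta$, and take a residue of $p\rest\eta$ in $M$. By Lemma \ref{top} and elementarity, the residue has an extension in $M$ with such a model. This extension is compatible with $p\rest\eta$, which proves the claim.

Now, in $t\wedge p$, add $i$ to $u_p(\eta)$, give $y$ the label $(i\cap y,x)$, and send $(i,x)$ to $y$. The result is a condition. It extends $p$, since it forces that no $\dot R$-tangle with $\dot R\in I_p(\eta)$ contains $(i,x)$. This proves (1).

For (2), note that $R$ has a $\beta$-name $\dot R$, by Lemmas \ref{closed} and \ref{cc}. By density there is $p\in G$ with $\dot R\in I_p(\eta)$ and $u\subseteq u_p(\eta)$. Then $D=\dom(g_p(\eta))$ is as required.
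\end{proof}

\begin{remark}
The property $(**)$ of \cite{MT} says the following. For every family of $\aleph_2$ injections from $\omega_2$ to $\omega_2$ there is an injection $h:\omega_2\to\omega_2$ such that, for each $f$ in the family, $f(x)\neq h(x)$ and $f(h(x))\neq h(x')$ for all distinct $x,x'$ outside some countable set. It holds in $W$. Indeed, the family belongs to some $W_\beta$, and we can take $h=g_\beta(\emptyset,\cdot)$ and apply Theorem \ref{prep}(2) to the equivalence relation generated by $f$.
\end{remark}

\section{The isomorphisms}

We now force over $W$ with a ccc iteration of length $\omega_3$. At each stage we treat all the available pairs of dense sets at once. We need a version of the familiar duplication argument for points separated by countable models, see \cite{ARS} and \cite{Tod}. A closed subset of $\RR^n$ is coded by the set of rational open boxes which meet it.

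\begin{lemma}\label{signs}
Let $E\subseteq\RR^n$ be closed, let $t\in E$, and let $S_1,\ldots,S_m$ be a partition of the set of coordinates. Let $N_1\subseteq\cdots\subseteq N_m$ be elementary submodels of $H(\omega_1)$ containing the code of $E$. Assume that, for $k\in S_j$, we have $t_k\notin N_j$ and, if $j<m$, $t_k\in N_{j+1}$. Then there is $\varepsilon\in\{-1,1\}^n$ with the following property. For every $\varphi\in\{-1,1\}^m$ there are $t',t''\in E$ such that
\[
\varphi_j\,\varepsilon_k\,(t'_k-t''_k)>0,\quad\mbox{for all }j\mbox{ and all }k\in S_j.
\]
\end{lemma}

\begin{proof}
By downward induction we define closed sets $E_j\subseteq\RR^{S_1\cup\cdots\cup S_j}$ which are coded in $N_1$ and contain the corresponding restrictions of $t$. Let $E_m=E$. Given $E_j$, its section at $t\rest(S_1\cup\cdots\cup S_{j-1})$ is nonempty and is coded in $N_j$, so it has a point $v\in N_j$. This point differs from $t\rest S_j$ in every coordinate. Choose rational open boxes $U_j\ni t\rest S_j$ and $U'_j\ni v$ whose corresponding sides are disjoint. For $k\in S_j$, let $\varepsilon_k=1$ if the $k$-th side of $U_j$ is above that of $U'_j$, and let $\varepsilon_k=-1$ otherwise. Let $E_{j-1}$ be the closure of the set $F_{j-1}$ of points at which the section of $E_j$ meets both $U_j$ and $U'_j$.

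Fix $\varphi$. By induction on $j$ we find $t',t''\in E_j$ such that, for all $l\leq j$, the pair $(t'\rest S_l,t''\rest S_l)$ is in $U_l\times U'_l$ if $\varphi_l=1$, and in $U'_l\times U_l$ otherwise. For $j=0$ there is nothing to do. The requirement is open, so the points found at stage $j-1$ may be taken in $F_{j-1}$. We can then extend them into the two boxes in either order.
\end{proof}

Suppose $\QQ$ is a ccc poset of size at most $\theta$ in $W_\beta$. By Lemma \ref{closed}, $W$ and every $W_\alpha$ with $\alpha\geq\beta$ are $\sigma$-closed extensions of $W_\beta$. So $\QQ$ remains ccc in these models and gets no new nice names for reals. Let $H$ be $W$-generic for $\QQ$. Then $W[H]$ and $W_\beta[H]$ have the same reals, and by the chain conditions $\theta^{\aleph_2}=\theta$ in all these models. Also, every thin relation in $W_\beta[H]$ is included in one from $W_\beta$, namely the one generated by the pairs which some condition forces to be equivalent.

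\begin{lemma}\label{product}
Let $\QQ$ and $H$ be as above. Consider all pairs $(A,B)\in W_\beta[H]$ such that, in that model, $A$ and $B$ are both $\aleph_1$-dense or both $\aleph_2$-dense. In $W_{\beta+2}[H]$ there are posets $\QQ_{A,B}$ of size at most $\aleph_2$ such that $\QQ_{A,B}$ adds an isomorphism from $A$ to $B$, and the finite support product of all of them is ccc.
\end{lemma}

\begin{proof}
Write $g$ for $g_\beta$. We first make some choices in $W_\beta[H]$. There are at most $\theta$ pairs, so we can give them distinct indices in $\mathcal P(\kappa)^V$. Let $(A,B)$ have index $i$ and let $\lambda=|A|$. A \emph{task} is a triple $(z,J,d)$, where $J$ is a rational interval and either $d=0$ and $z\in A$, or $d=1$ and $z\in B$. Its \emph{target set} is $B\cap J$ in the first case and $A\cap J$ in the second. Enumerate the tasks as $(z_s,J_s,d_s)$, for $s\in\{i\}\times\lambda$, and let $T_s$ be the corresponding target sets. For each of the countably many target sets $T$ and each $\delta\leq\omega_2$ of cardinality $\lambda$, fix a bijection $b^i_{T,\delta}:\delta\to T$.

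Now work in $W_{\beta+2}[H]$. Let $\delta_i$ be the least ordinal above all $g(i,x)$ with $x<\lambda$. It has cardinality $\lambda$. For $s\in\{i\}\times\lambda$ let
\[
v_s=b^i_{T_s,\delta_i}(g(s)).
\]
The \emph{pair of $s$} is $(z_s,v_s)$ if $d_s=0$, and $(v_s,z_s)$ if $d_s=1$. Let $\QQ_{A,B}$ be the set of finite strictly increasing functions consisting of such pairs, ordered by reverse inclusion. Every point of $A$ and every point of $B$ has a possible partner in every rational interval. So the union of a generic filter is an isomorphism from $A$ onto $B$.

It suffices to show that a product of finitely many of these posets is ccc. Let $u$ be the set of their indices. Say that $\nu<\omega_2$ is \emph{linked} to a real $z$ if, for some $i\in u$, either $z=z_{(i,\nu)}$ or $z=b^i_{T,\delta_i}(\nu)$ for some $T$. This relation belongs to $W_\beta[H]$, and its sections in both directions are countable. Note that $x_s$ is linked to $z_s$ and $g(s)$ is linked to $v_s$.

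Let $p_\iota$, for $\iota<\omega_1$, be distinct conditions in the product. Represent $p_\iota$ by a finite set of sources in $u\times\omega_2$, one for each of its pairs. We may assume that these sets form a $\Delta$-system, and that their parts $a_\iota=\{s^\iota_1,\ldots,s^\iota_n\}$ outside the root have the same size $n>0$. Surround each pair by a rational box so that, within each factor, distinct boxes have disjoint projections on both axes. We may assume that these boxes, as well as the index of $s^\iota_j$ and the value $d_{s^\iota_j}$, do not depend on $\iota$. Write $z^\iota_j$ and $v^\iota_j$ for the two reals associated with $s^\iota_j$. Then $p_\iota$ and $p_{\iota'}$ are compatible provided that
\begin{equation}\tag{$\dagger$}
(z^\iota_j-z^{\iota'}_j)(v^\iota_j-v^{\iota'}_j)>0,\quad\mbox{for all }j\leq n.
\end{equation}

Let $E\subseteq\RR^{2n}$ be the closure of the set of tuples $t^\iota=(z^\iota_1,v^\iota_1,\ldots,z^\iota_n,v^\iota_n)$. Its code is in $W_\beta[H]$. Choose $\delta<\omega_2$ above $x_s$ and $g(s)$ for all $s\in\bigcup_\iota a_\iota$, and let $Y$ be the set of reals linked to ordinals below $\delta$. In $W_\beta[H]$, choose a continuous increasing chain $(N_\rho:\rho<\omega_1)$ of countable elementary submodels of $H(\omega_1)$ which covers $Y$, with the code of $E$ in $N_0$. The \emph{rank} of $z\in Y$ is the least $\rho$ such that $z\in N_\rho$. It is zero or a successor.

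The pairs of ordinals below $\delta$ which are linked to reals of equal rank generate a thin relation in $W_\beta[H]$. Let $R\in W_\beta$ be a thin relation including it, and let $D$ be given by Theorem \ref{prep}(2) for $R$ and $u$. There are only countably many sources $s$ with index in $u$ such that $z_s$ or $v_s$ is in $N_0$. Since the $a_\iota$ are pairwise disjoint, we can fix $\iota$ such that $a_\iota\cap D=\emptyset$ and no coordinate of $t^\iota$ has rank zero.

No subset of $a_\iota$ is an $R$-tangle. So we can repeatedly remove from $a_\iota$ a source which witnesses that what is left is not a tangle. Listing the sources in the reverse order of removal and renumbering accordingly, we get:
\begin{itemize}
\item[$(\ddagger)$] for every $j$, the rank of $v^\iota_j$ is different from the ranks of $z^\iota_1,\ldots,z^\iota_j$ and of $v^\iota_1,\ldots,v^\iota_{j-1}$.
\end{itemize}

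Partition the coordinates of $t^\iota$ according to their ranks $\rho_1+1<\cdots<\rho_m+1$. Apply Lemma \ref{signs} with the models $N_{\rho_1},\ldots,N_{\rho_m}$ to get $\varepsilon$. We choose $\varphi$ in $n$ steps. At step $j$, first fix the value of $\varphi$ on the block of $z^\iota_j$, unless this has already been done. By $(\ddagger)$ the value on the block of $v^\iota_j$ is still free. Choose it so that Lemma \ref{signs} prescribes the same sign at these two coordinates. We obtain two points of $E$ which satisfy the inequalities in $(\dagger)$. Since these inequalities are strict, two of the original tuples satisfy them as well. The corresponding conditions are compatible.
\end{proof}

We can now put the two parts together.

\begin{teo}\label{final}
Suppose $\kappa$ is subcompact and $\theta=2^\kappa$. Then there is a generic extension in which $\omega_1$ and all cardinals $\geq\kappa$ are preserved, $\kappa=\omega_2$, $2^{\aleph_0}=\theta$, and $\MA_{\aleph_2}$, $\BA_{\aleph_1}$ and $\BA_{\aleph_2}$ hold.
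\end{teo}

\begin{proof}
By choosing names recursively in $V$, we define a finite support ccc iteration $(\QQ_\xi:\xi\leq\omega_3)$ in $W$. We arrange that $(\QQ_\zeta:\zeta\leq\xi)$ belongs to $W_{2\cdot\xi}$ and that $|\QQ_\xi|\leq\theta$. We write $H_\xi$ for the generic filter on $\QQ_\xi$.

The first iterand adds $\theta$ Cohen reals. At stage $\xi\geq1$, work in $W_{2\cdot\xi+2}[H_\xi]$ and start with the family of posets given by Lemma \ref{product} for $\beta=2\cdot\xi$. Add to it a maximal collection of posets on subsets of $\omega_2$ such that the finite support product $\Pi_\xi$ of the whole family is still ccc. This is possible by Zorn's lemma, since the ccc of such a product depends only on its finite subproducts. We let $\Pi_\xi$ be the next iterand. It has size at most $\theta$.

Let $H$ be $W$-generic for $\QQ_{\omega_3}$. Since $\theta^{\aleph_0}=\theta$, we have $2^{\aleph_0}=\theta$ in $W[H]$. A nice $\QQ_{\omega_3}$-name for a subset of $\omega_2$ has size at most $\aleph_2$, so it is a $\QQ_\xi$-name for some $\xi<\omega_3$. By the $\kappa^+$-chain condition of $\PP$, it belongs to $W_{2\cdot\xi}$ if $\xi$ is large enough. Therefore any two $\lambda$-dense sets of $W[H]$, for $\lambda\in\{\aleph_1,\aleph_2\}$, belong to some $W_{2\cdot\xi}[H_\xi]$ together with their enumerations. They are $\lambda$-dense there, and $\Pi_\xi$ makes them isomorphic.

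For $\MA_{\aleph_2}$ it is enough to consider posets on subsets of $\omega_2$. Suppose $p\in\QQ_{\omega_3}$ forces that $\dot{\mathbb S}$ is such a poset, that it is ccc, and that $\dot{\mathcal D}$ is an $\omega_2$-sequence of dense subsets of it. Choose $\xi\geq1$ such that $p\in\QQ_\xi$ and both names may be taken to be $\QQ_\xi$-names in $W_{2\cdot\xi}$. We claim that $p$ forces $\dot{\mathbb S}$ to be a factor of $\Pi_\xi$. Otherwise, for some generic $H_\xi$ containing $p$, maximality implies that $\Pi_\xi\times\mathbb S$ is not ccc. Since $\Pi_\xi$ is ccc, some condition in it then forces that $\mathbb S$ has an uncountable antichain. This contradicts the choice of $p$. So stage $\xi$ adds a filter on $\mathbb S$ meeting all the given dense sets.
\end{proof}

By a theorem of Laver \cite{Laver}, a forcing of size $\kappa$ makes the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing. If $\theta$ is infinite and $\theta^\kappa=\theta$, we can then add $\theta$ Cohen subsets of $\kappa$. This makes $2^\kappa=\theta$, preserves all cardinals $\geq\kappa$, and keeps $\kappa$ supercompact. Theorem \ref{final} now gives the result stated in the introduction.

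\begin{coro}
Suppose $\kappa$ is supercompact and $\theta$ is an infinite cardinal with $\theta^\kappa=\theta$. Then there is a generic extension preserving all cardinals $\geq\kappa$ in which $\kappa=\omega_2$ and $\BA_{\aleph_1}+\BA_{\aleph_2}+\MA_{\aleph_2}+2^{\aleph_0}=\theta$ holds. \qed
\end{coro}

\end{document}
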